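\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\bbS{\mathbb{S}}
\def\be{\mathbf{e}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}

\title{Fisher's self-avoiding walk bound for the Heisenberg and $O(N)$ ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the classical $O(N)$ ferromagnet on an arbitrary graph, with an arbitrary number of components, we prove that the two-point function is at most the sum, over self-avoiding paths, of the one-dimensional correlations along the paths. We also find the exact range of couplings in which no graph of a given maximal degree is magnetized by distant aligned spins. It is the range predicted by the Bethe approximation, including its endpoint.
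\end{abstract}

\section{Introduction}

The classical $O(N)$ ferromagnet assigns a unit vector of $\mathbb{R}^N$ to each vertex of a graph and favors configurations in which neighboring vectors are aligned. The cases $N=1,2,3$ are the Ising, plane rotator and Heisenberg models. There are two traditional estimates of the critical temperature. The mean field approximation replaces the neighbors of a spin by their average. The more accurate Bethe approximation replaces the graph by a regular tree of the same degree.

In 1967 Fisher \cite{Fi} proved that the two-point function of the Ising model is bounded by the generating function of self-avoiding paths with weight $\tanh J$ per edge, where $J$ is the coupling. In particular, the Bethe temperature is an upper bound for the critical temperature. For $N=2$, the inequality of Lieb and Rivasseau \cite{Li,Ri} provides the corresponding weight $I_1(J)/I_0(J)$, where $I_k$ are the modified Bessel functions.

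This paper concerns the same question for $N\geq 3$, where, as far as we know, it has remained open. The bounds known to us are of mean field type. Simon \cite{Si}, Aizenman and Simon \cite{AS}, and Brydges, Fr\"ohlich and Spencer \cite{BFS} showed that there is no order above the mean field temperature, and \cite{BFS} contains some refinements. These bounds give the weight $J/N$ to a step and are not exact on trees. The main obstacle is the lack of correlation inequalities. Those available for $N=3,4$ come from writing the model as two coupled models with at most two components, and this does not extend to larger $N$; see \cite[Appendix A]{GM} for a recent account. There is also no general principle that would make trees extremal. Weitz \cite{We} proved such a statement for the hard-core model, but Sly \cite{Sl} showed that it fails for some spin systems.

Our first result is Fisher's inequality for every $N$. The weight of an edge is the correlation $\rho(J)$ of two spins joined by that edge alone, so the inequality is an equality on trees. For the Heisenberg model on $\mathbb{Z}^3$ it gives exponential decay for $J\leq 0.65$. The mean field bound is $0.5$, and simulations place the transition near $0.693$ \cite{HJ}. Our second result treats the borderline case, in which the sum over paths need not be small.

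Together, the results divide the couplings into three classes with respect to graphs of maximal degree $b+1$. If $b\rho(J)<1$, the magnetization induced by aligned spins decays exponentially with the distance, uniformly over all such graphs. If $b\rho(J)=1$, it still tends to zero uniformly. If $b\rho(J)>1$, the regular tree is magnetized, by a theorem of Pemantle and Steif \cite{PS}.

Our argument resembles the scheme that Dolgopyat, Hebbar, Koralov and Perlman \cite{DHKP} used for multi-type branching processes with time-dependent rates. It has two parts. First, a recursion for generating functions whose coefficients change at each step is controlled by cones that all the steps respect, so that the growth is measured by a product $\Lambda_k$ of one-step eigenvalues. Second, in the borderline case one passes to the reciprocal of a scalar functional, and the nonlinear corrections telescope into a series in $1/\Lambda_k$. Here the recursion runs along the tree of self-avoiding paths, and it changes at each step because the visited vertices are frozen. The cones are different. We use the second part of the scheme in Lemma~\ref{lem:good}, where the spin-flip symmetry replaces the series by $\sum\Lambda_k^{-2}$.

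Several other ideas are borrowed. Taking reciprocals goes back, for branching processes, to Agresti \cite{Ag}. Pemantle and Peres \cite{PP} used the scalar recursion of Section~\ref{sec:crit} for the Ising model on trees. The tree of paths and the splitting of a vertex into copies come from Godsil \cite{Go} and Weitz \cite{We}. Expansions of the $O(N)$ model in pairings are standard; see \cite{BFS,LT}. Appendix~\ref{app:A} uses a two-point maximum principle with reflected variations, as in \cite{IL,AC}.

Section~\ref{sec:res} contains the definitions and the statements. The two theorems are proved in Sections~\ref{sec:paths} and~\ref{sec:crit}, and Section~\ref{sec:Zd} applies the first of them to the cubic lattice.

\section{Notation and main results}\label{sec:res}

Fix $N\geq 2$. Let $\bbS$ be the unit sphere of $\mathbb{R}^N$, and let $d\sigma$ be the uniform probability measure on it. Let $G=(V,E)$ be a finite simple graph with couplings $J_{uv}\geq 0$, $uv\in E$. We write $\langle\cdot\rangle$ for the expectation with respect to the probability measure on $\bbS^V$ proportional to
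\[
\exp\Big(\sum_{uv\in E}J_{uv}\,\sigma_u\cdot\sigma_v\Big)\prod_{v\in V}d\sigma_v .
\]
Put $m_0=1$ and $m_{k+1}=m_k/(N+2k)$. Then
\begin{equation}\label{Phi}
\int e^{X\cdot\tau}\,d\tau=\Phi(|X|^2/2),\qquad\text{where}\quad \Phi(t)=\sum_{k\geq0}\frac{m_k t^k}{k!}.
\end{equation}
Define
\[
\Theta=\frac{\Phi'}{\Phi},\qquad \rho(J)=J\,\Theta(J^2/2)=\frac{I_{N/2}(J)}{I_{N/2-1}(J)} .
\]
Under the density proportional to $e^{J\sigma\cdot\tau}$, the mean of $\tau$ is $\rho(J)\sigma$. The function $\rho$ increases from $0$ to $1$ on $[0,\infty)$. It satisfies $\rho(J)\leq J/N$, and $\rho(J)\sim J/N$ as $J\to0$. For $N=3$ we have $\rho(J)=\coth J-1/J$.

A \emph{path} is a sequence $\eta=(\eta_0,\dots,\eta_k)$ of distinct vertices in which consecutive vertices are adjacent. Its length is $k$. We set
\[
\Lambda(\eta)=\prod_{i=1}^{k}\rho(J_{\eta_{i-1}\eta_i}).
\]
For $I\subset V$ and $x\neq z$, let
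\begin{equation}\label{defA}
A_I(x,z)=\sum_{\eta}\Lambda(\eta_0,\dots,\eta_{k-1})\,J_{\eta_{k-1}\eta_k},
\end{equation}
where the sum is over the paths from $x$ to $z$, of any length $k\geq1$, with $\eta_1,\dots,\eta_{k-1}\in I$.

\begin{thm}\label{thm1}
The following bounds hold for every $N\geq2$, every finite graph and all non-negative couplings.

(a) For $x\neq y$,
\begin{equation}\label{fisher}
0\leq\langle\sigma_x\cdot\sigma_y\rangle\leq\sum_{\eta:\,x\to y}\Lambda(\eta),
\end{equation}
where the sum is over all paths from $x$ to $y$.

(b) For $I\subset V$, $x\in I$ and $y\notin I$,
\begin{equation}\label{simon}
\langle\sigma_x\cdot\sigma_y\rangle\leq\frac1N\sum_{z\notin I}A_I(x,z)\,\langle\sigma_z\cdot\sigma_y\rangle .
\end{equation}
\end{thm}

\begin{rem}
On a tree, integrating the spins one at a time shows that $\langle\sigma_x\cdot\sigma_y\rangle=\Lambda(\eta)$ for the unique path from $x$ to $y$. So the weight $\rho$ in \eqref{fisher} cannot be lowered. Inequality \eqref{simon} has the form of the Simon--Lieb inequality, but its coefficients are sums over paths and not correlation functions.
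\end{rem}

Fix $\be\in\bbS$. For a non-empty set $S\subset V$, let $M^S_x$ be the mean of $\sigma_x\cdot\be$ when all the spins in $S$ are set equal to $\be$. Merge $S$ into one vertex $y$, deleting loops and adding the couplings of parallel edges. By rotation invariance, $M_x^S$ equals $\langle\sigma_x\cdot\sigma_y\rangle$ for the merged graph. Thus Theorem~\ref{thm1} also bounds magnetizations.

Given an integer $b\geq2$, let
\[
M_n(J)=\sup M_x^S,
\]
where the supremum is over all finite graphs with degrees at most $b+1$, all couplings with values in $[0,J]$, and all $x$ and $S$ with $\dist(x,S)\geq n$. If $b\rho(J)<1$, then counting paths in \eqref{simon} shows that $M_n(J)$ decays exponentially. The next theorem completes the picture.

\begin{thm}\label{thm2}
We have $\lim_{n\to\infty}M_n(J)=0$ if and only if $b\rho(J)\leq1$. Moreover, there is a constant $C=C(N,b)$ such that
\begin{equation}\label{critbound}
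M_n(J)\leq\frac{C}{\sqrt{\log n}}\qquad\text{whenever } n\geq2 \text{ and } b\rho(J)\leq1+\frac1n .
\end{equation}
\end{thm}

\begin{rem}
Since $M_n(J)$ is non-increasing in $n$, \eqref{critbound} also shows that $\lim_n M_n(J)$ tends to zero as $b\rho(J)\downarrow1$. We do not expect the logarithmic rate to be optimal. Our results concern free, periodic and aligned boundary conditions. We do not prove that the Gibbs measure of a general graph is unique when $b\rho(J)\leq 1$.
\end{rem}

The proof of Theorem~\ref{thm2} uses the following estimate. For a function $\varphi$ on $\bbS$, let
\[
\|\varphi\|=\sup_{\sigma\neq\tau}\frac{|\varphi(\sigma)-\varphi(\tau)|}{|\sigma-\tau|},\qquad
T_J\varphi(\sigma)=\log\int e^{J\sigma\cdot\tau+\varphi(\tau)}\,d\tau ,
\]
where $|\cdot|$ is the Euclidean norm of $\mathbb{R}^N$. For each $a$, the functions $e^\varphi$ with $\|\varphi\|\leq a$ form a convex cone.

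\begin{prop}\label{prop:cone}
For each $J^*>0$ there is $c=c(N,J^*)>0$ such that, for all $J\in[0,J^*]$ and all Lipschitz functions $\varphi$,
\[
\|T_J\varphi\|\leq\frac{\rho(J)\,\|\varphi\|}{\sqrt{1+c\|\varphi\|^2}} .
\]
\end{prop}

The proposition is proved in Appendix~\ref{app:A}. It is not needed for Theorem~\ref{thm1}.

\section{Spins vs paths}\label{sec:paths}

We regard a partially integrated partition function as a generating function in the scalar products of the remaining spins.

For a finite set $B$, let $\cR_B$ be the set of everywhere convergent power series with non-negative coefficients in the independent variables $s_{uv}=s_{vu}$, where $u\neq v$ belong to $B$. We use the convention $s_{uu}=1$ and write $\partial_{uv}$ for $\partial/\partial s_{uv}$. The notation $f\preceq g$ means that each coefficient of $f$ is at most the corresponding coefficient of $g$.

For $j\notin B$, define a linear map $\cI_j:\cR_{B\cup\{j\}}\to\cR_B$ as follows. It treats the variables without the index $j$ as constants. It annihilates the monomials of odd degree in the variables $s_{ju}$, and
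\begin{equation}\label{wick}
\cI_j[s_{ju_1}\cdots s_{ju_{2k}}]=m_k\sum_{\pi}\ \prod_{\{i,l\}\in\pi}s_{u_iu_l},
\end{equation}
where $\pi$ runs over the pairings of $\{1,\dots,2k\}$. Equivalently, as power series in auxiliary variables $t_u$,
\begin{equation}\label{gen}
\cI_j\exp\Big(\sum_{u\in B}t_us_{ju}\Big)=\Phi\Big(\frac12\sum_{u,v\in B}t_ut_vs_{uv}\Big).
\end{equation}
Since $m_k(2k-1)!!\leq1$, applying $\cI_j$ does not increase the value of a series at the point where all variables equal a given $R\geq1$. Hence $\cI_j$ does map into $\cR_B$. It clearly preserves $\preceq$. By \eqref{Phi} and \eqref{gen}, after the substitution $s_{uv}=\sigma_u\cdot\sigma_v$ it becomes integration with respect to $d\sigma_j$.

The maps $\cI_j$ and $\cI_l$ commute. Indeed, apply them to a monomial in either order. The results are two polynomials whose coefficients are rational functions of $N$. By Fubini's theorem, they agree on the Gram matrices of unit vectors in $\mathbb{R}^N$. For all large integers $N$, the off-diagonal entries of these matrices fill a set with non-empty interior, so the coefficients agree. Being rational in $N$, they agree for every $N\geq 2$.

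We can therefore define, for $I\subset V$,
\[
Z_I=\Big(\prod_{j\in I}\cI_j\Big)\exp\Big(\sum_{uv\in E}J_{uv}s_{uv}\Big)\in\cR_{V\setminus I}.
\]
The number $Z_V$ is the partition function. The cones that we use are $\{f:\partial_{xy}f\preceq af\}$, $a\geq 0$. The following lemma, whose proof is postponed to the end of the section, describes the effect of one edge on them.

\begin{lem}\label{lem:step}
Let $f\in\cR_{B\cup\{j\}}$ and $y\in B$.

(a) If $x\in B\setminus\{y\}$ and $f$ contains no variable with the index $x$, then, for $J\geq0$,
\[
\partial_{xy}\,\cI_j[e^{Js_{xj}}f]\preceq\rho(J)\,\cI_j[e^{Js_{xj}}\,\partial_{jy}f].
\]

(b) We have $\displaystyle \cI_j[s_{jy}f]\preceq\frac1N\sum_{z\in B}s_{zy}\,\cI_j[\partial_{jz}f]$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm1}]
(PART I) We claim that, for every graph, every $I\subset V$ and all distinct $x,y\notin I$,
\begin{equation}\label{claim}
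\partial_{xy}Z_I\preceq A_I(x,y)\,Z_I .
\end{equation}
We use induction on $|I|$, for all graphs simultaneously.

Let $j_1,\dots,j_p$ be the neighbors of $x$. Form a graph $G'$ by replacing $x$ with new vertices $x_1,\dots,x_p$, where $x_i$ is joined only to $j_i$, with the coupling $J_i=J_{xj_i}$. Let $Z'_I$ be the series for $G'$. Let $\Pi$ be the substitution that replaces every index $x_i$ by $x$; in particular, $\Pi s_{x_ix_l}=1$. By \eqref{wick}, $\Pi$ commutes with $\cI_j$ for $j\in I$. Hence $Z_I=\Pi Z_I'$, and the chain rule gives
\begin{equation}\label{split}
\partial_{xy}Z_I=\sum_{i=1}^p\Pi\,\partial_{x_iy}Z'_I .
\end{equation}
We estimate each term.

Suppose first that $j_i\notin I$. Then the index $x_i$ occurs in $Z_I'$ only through the factor $e^{J_is_{x_ij_i}}$. So $\partial_{x_iy}Z_I'$ equals $J_iZ_I'$ if $j_i=y$, and it vanishes otherwise. This is the only case when $I$ is empty.

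Now suppose that $j=j_i\in I$. Applying $\cI_j$ last, we get
\[
Z'_I=\cI_j[e^{J_is_{x_ij}}f],
\]
where $f$ is the series of the graph $G'-x_i$ in which the vertices of $I\setminus\{j\}$ have been integrated. By the induction hypothesis, $\partial_{jy}f\preceq A_{I\setminus\{j\}}(j,y)f$. The constant is the same for $G'-x_i$ as for $G$, because the paths that define it avoid $x$ and its copies. Lemma~\ref{lem:step}(a) now gives
\[
\partial_{x_iy}Z'_I\preceq\rho(J_i)\,A_{I\setminus\{j\}}(j,y)\,Z'_I .
\]

The substitution $\Pi$ preserves $\preceq$. Splitting the paths in \eqref{defA} according to their first step, we see that
\[
A_I(x,y)=J_{xy}+\sum_{j\in I}\rho(J_{xj})\,A_{I\setminus\{j\}}(j,y),
\]
where $J_{uv}=0$ for non-adjacent vertices. Thus \eqref{split} yields \eqref{claim}.

\medskip
(PART II) We prove \eqref{simon}. Apply Lemma~\ref{lem:step}(b) with $j=x$ and $f=Z_{I\setminus\{x\}}$, and then use \eqref{claim}. Since $A_{I\setminus\{x\}}(x,z)=A_I(x,z)$, we get
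\[
\cI_x[s_{xy}Z_{I\setminus\{x\}}]\preceq\frac1N\sum_{z\notin I}A_I(x,z)\,s_{zy}\,Z_I .
\]
Apply the maps $\cI_j$, $j\notin I$, to both sides and divide by $Z_V$. The result is \eqref{simon}.

\medskip
(PART III) We prove \eqref{fisher}. The lower bound holds because the maps $\cI_j$ preserve positivity. For the upper bound, attach a new vertex $y'$ to $y$ by an edge with coupling $\eps$. Integrating $\sigma_{y'}$ shows that, in the enlarged graph, the correlation of $\sigma_x$ and $\sigma_{y'}$ is $\rho(\eps)\langle\sigma_x\cdot\sigma_y\rangle$. By \eqref{simon} with $I=V$,
\[
\rho(\eps)\,\langle\sigma_x\cdot\sigma_y\rangle\leq\frac{\eps}{N}\sum_{\eta:\,x\to y}\Lambda(\eta).
\]
Divide by $\rho(\eps)$ and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We first show that
\begin{equation}\label{ratio}
\Phi^{(k+1)}(t)\leq\Theta(t)\,\Phi^{(k)}(t),\qquad t\geq0,\ k\geq0 .
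\end{equation}
By continuity, we may assume that $t>0$. Let $K$ be a random integer such that $\mathbb{P}(K=i)$ is proportional to $m_it^i/i!$, and let $(K)_k=K(K-1)\cdots(K-k+1)$. Then
\[
\frac{t^k\Phi^{(k)}(t)}{\Phi(t)}=\mathbb{E}\,(K)_k,\qquad
\frac{t^k\Phi^{(k+1)}(t)}{\Phi(t)}=\mathbb{E}\,\frac{(K)_k}{N+2K},\qquad
\Theta(t)=\mathbb{E}\,\frac1{N+2K}.
\]
A non-decreasing and a non-increasing function of $K$ have non-positive covariance. This proves \eqref{ratio}.

(a) Both sides are linear in $f$ and commute with multiplication by the variables that involve neither $j$ nor $x$. So it suffices to consider monomials in the variables $s_{ju}$, $u\in B\setminus\{x\}$. Up to positive factors, these are the coefficients in $t$ of
\[
f_t=\exp\Big(\sum_{u\neq x}t_us_{ju}\Big).
\]
It is therefore enough to prove the inequality for $f_t$, coefficientwise in both $s$ and $t$. By \eqref{gen},
\[
\cI_j[e^{Js_{xj}}f_t]=\Phi\Big(\frac{J^2}{2}+L\Big),\qquad
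L=J\sum_{u\neq x}t_us_{xu}+\frac12\sum_{u,v\neq x}t_ut_vs_{uv}.
\]
Since $\partial_{jy}f_t=t_yf_t$, the inequality to be proved is
\[
J\,t_y\,\Phi'\Big(\frac{J^2}{2}+L\Big)\preceq\rho(J)\,t_y\,\Phi\Big(\frac{J^2}{2}+L\Big).
\]
Expand both sides in powers of $L$, which has non-negative coefficients. The comparison then follows term by term from \eqref{ratio} at the point $J^2/2$.

(b) In the same way, take $f_t=\exp(\sum_{u\in B}t_us_{ju})$ and put $L_0=\frac12\sum_{u,v}t_ut_vs_{uv}$. The left side is
\[
\frac{\partial}{\partial t_y}\Phi(L_0)=\Phi'(L_0)\sum_z t_zs_{zy},
\]
and the right side is $N^{-1}\Phi(L_0)\sum_zt_zs_{zy}$. It remains to note that $m_{k+1}\leq m_k/N$.
\end{proof}

\section{Absence of magnetization at the threshold}\label{sec:crit}

When $b\rho(J)=1$, the weight of a path is essentially its probability under the non-backtracking random walk. Near a short cycle this walk has a chance to intersect itself, which makes the sum over paths smaller. Away from short cycles there is no such gain, and we use the nonlinear recursion instead.

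\begin{proof}[Proof of Theorem~\ref{thm2}]
The proof uses two lemmas, which are proved at the end of the section.

We begin with \eqref{critbound}. Since $M_n(J)\leq1$, we may assume that $n$ is large. Since $M_n(J)$ is non-decreasing in $J$ by its definition, we may also assume that
\[
\lambda:=b\rho(J)=1+\frac1n .
\]
Then $J\leq J^*:=\rho^{-1}(3/4)$. Put
\[
r=\Big\lfloor\frac{\log n}{8\log b}\Big\rfloor,\qquad n'=\lfloor n/2\rfloor ,
\]
so that $2\leq r\leq n'$ and $b^{-4r}\geq n^{-1/2}$.

Fix a graph, couplings, $x$ and $S$ as in the definition of $M_n(J)$. Call a vertex $z$ \emph{good} if distinct non-backtracking walks of length at most $r$ starting at $z$ have distinct endpoints. Call it \emph{bad} otherwise.

\begin{lem}\label{lem:good}
There is a constant $C_1=C_1(N,b)$ such that, if $z$ is good and $\dist(z,S)\geq r$, then
\[
M_z^S\leq C_1\Big(\sum_{k=1}^{r-1}\frac{1}{\Lambda_k^{2}}\Big)^{-1/2},\qquad\text{where }\Lambda_k=\lambda^k .
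\]
\end{lem}

Since $\Lambda_k\leq e$ for $k\leq n$, this bound is at most $C_2r^{-1/2}$. If $x$ is good, we are done.

Suppose that $x$ is bad, and let $I$ be the set of bad vertices at distance less than $n'$ from $x$. No vertex of $I$ belongs to $S$ or is adjacent to $S$. Applying \eqref{simon} to the graph in which $S$ is merged, we get
\begin{equation}\label{use}
M_x^S\leq\frac1N\sum_{z\notin I}A_I(x,z)\,M_z^S .
\end{equation}

Consider the following random walk started at $x$. At the first step, it moves to each neighbor with probability $1/(b+1)$. At each later step, it moves to each neighbor other than the previous vertex with probability $1/b$. With the remaining probability it dies. Let $p_k$ be the probability that the walk makes at least $k$ steps and that its first $k+1$ positions are distinct and bad.

\begin{lem}\label{lem:walk}
For $k\geq1$, we have $p_k\leq(1-b^{-4r})^{\lfloor(k-1)/(4r)\rfloor}$.
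\end{lem}

A path $\eta$ of length $k$ has weight at most
\[
J\rho(J)^{k-1}=(b+1)J\,\lambda^{k-1}\,\mathbb{P}(\text{the walk begins with }\eta)
\]
in \eqref{defA}. The paths that occur in \eqref{use} stop at their first exit from $I$, so the corresponding events are disjoint. Such a path of length less than $n'$ ends at a good vertex, whose distance from $S$ is at least $n-n'\geq r$. The paths of a given length $k\geq n'$ have total probability at most $p_{k-1}$. Therefore
\[
M_x^S\leq\frac{(b+1)J^*}{N}\bigg(\frac{eC_2}{\sqrt r}+\sum_{k\geq n'}\exp\Big(\frac kn-\frac1{\sqrt n}\Big\lfloor\frac{k-2}{4r}\Big\rfloor\Big)\bigg).
\]
For large $n$ the exponent is at most $1-k/(8r\sqrt n)$, so the sum is $O(e^{-n^{1/3}})$. This proves \eqref{critbound}, and hence $M_n(J)\to0$ when $b\rho(J)\leq1$.

Now let $b\rho(J)>1$. Consider the rooted tree in which every vertex has $b$ children, with constant coupling $J$. Let $f_n$ be the density of the spin at the root when the spins at depth $n$ equal $\be$. Pemantle and Steif \cite{PS} proved that, on a tree of bounded degree whose branching number exceeds $1/\rho(J)$, the model has a robust phase transition. This includes the statement
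\[
\inf_n\,\sup_{\sigma}|f_n(\sigma)-1|>0 .
\]

Each $f_n$ is a non-decreasing function of $\sigma\cdot\be$. Indeed, this property is preserved by products of positive functions. It is also preserved by the kernel $e^{J\sigma\cdot\tau}$: to compare the values at two points, pair each $\tau$ with its image under the reflection that exchanges these points. Moreover, $\|\log f_n\|\leq bJ$, so the sequence is precompact in the uniform norm. Every limit point is a non-constant, non-decreasing function of $\sigma\cdot\be$, and so has positive magnetization. Thus $\liminf_nM_n(J)>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Since $z$ is good, the edges with an endpoint at distance less than $r$ from $z$ form a tree rooted at $z$. No vertex of depth less than $r$ belongs to $S$. Condition on all the spins at distance at least $r$ from $z$. The conditional density of $\sigma_z$ is proportional to $e^{\varphi_z}$, where the functions $\varphi_v$ are defined recursively by
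\[
\varphi_v(\sigma)=\sum_{w}J_{vw}\,\sigma\cdot\sigma_w\quad\text{at depth } r-1,\qquad
\varphi_v=\sum_wT_{J_{vw}}\varphi_w\quad\text{at smaller depths}.
\]
Both sums are over the children of $v$.

Let $c$ be the constant of Proposition~\ref{prop:cone}, and define
\[
a_1=bJ,\qquad a_{k+1}=\frac{\lambda a_k}{\sqrt{1+ca_k^2}} .
\]
The map $a\mapsto a/\sqrt{1+ca^2}$ is increasing. By the proposition and induction, $\|\varphi_v\|\leq a_k$ for $v$ at depth $r-k$, $1\leq k<r$. The root has at most $b+1$ children, so $\|\varphi_z\|\leq\frac32a_r$.

Taking reciprocals, we get
\[
\frac1{a_{k+1}^2}=\frac1{\lambda^2}\Big(\frac1{a_k^2}+c\Big),\qquad\text{and so}\qquad
\frac1{a_r^2}=\frac1{\Lambda_{r-1}^2a_1^2}+c\sum_{k=1}^{r-1}\frac1{\Lambda_k^2}.
\]
Finally, $|\varphi_z(\sigma)-\varphi_z(-\sigma)|\leq2\|\varphi_z\|$. Pairing $\sigma$ with $-\sigma$, we see that the conditional mean of $\sigma_z\cdot\be$ is at most $\tanh\|\varphi_z\|\leq\|\varphi_z\|$. Averaging over the conditioning proves the lemma.
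\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Suppose that the walk has just moved from $w^-$ to $w$. Call a non-backtracking walk from $w$ \emph{forward} if its first step, if it has one, is not to $w^-$. We claim that one of the following holds:

(i) some forward walk of positive length at most $4r$ ends at $w$;

(ii) every forward walk of length $r$ ends at a good vertex.

Indeed, suppose that a forward walk of length $r$ ends at a bad vertex. Append to it two distinct non-backtracking walks of length at most $r$ with the same endpoint, and erase the backtracks. At most $r$ steps of the original walk are erased. We obtain two distinct forward walks $\gamma,\gamma'$ of length at most $2r$ with the same endpoint. Delete their common final edges. If one of them becomes trivial, the other one satisfies (i). Otherwise, $\gamma$ followed by the reversal of $\gamma'$ satisfies (i).

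In case (i), the random walk returns to $w$ within $4r$ steps with probability at least $b^{-4r}$. In case (ii), it dies or reaches a good vertex within $r$ steps. Apply this at the times $1,\,1+4r,\,1+8r,\dots$ and use the Markov property.
\end{proof}

\section{The cubic lattice}\label{sec:Zd}

Consider the nearest-neighbor model on $\mathbb{Z}^d$ with constant coupling $J$. Let $c_k$ be the number of paths of length $k$ from the origin, and let $\mu=\lim c_k^{1/k}$ be the connective constant.

\begin{cor}\label{cor:Zd}
Suppose that $\mu\rho(J)<1$. There are constants $C,\kappa>0$ such that, on every finite subgraph of $\mathbb{Z}^d$ and every discrete torus,
\[
\langle\sigma_x\cdot\sigma_y\rangle\leq Ce^{-\kappa\dist(x,y)},\qquad M_x^S\leq Ce^{-\kappa\dist(x,S)} .
\]
In an external field $h\be$, $h>0$, the mean of $\sigma_x\cdot\be$ is at most $Ch$. In particular, the spontaneous magnetization vanishes.
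\end{cor}

\begin{proof}
Paths on a torus lift to paths in $\mathbb{Z}^d$, so in all cases there are at most $c_k$ paths of length $k$ from $x$. The first bound follows from \eqref{fisher}. The second follows from \eqref{simon} with $S$ merged and $I=V\setminus S$. For the last one, join a new vertex $y$ to all the others with coupling $h$ and take $I=V$. Then \eqref{simon} gives the bound $(h/N)\sum_{k\geq0}c_k\rho(J)^k$.
\end{proof}

We do not use monotonicity in $J$, so we introduce two critical values. Let $J_-$ be the supremum of those $J$ such that, for every smaller coupling, correlations decay exponentially, uniformly over tori. Let $J_+$ be the infimum of those $J$ such that, for every larger coupling, there is long-range order on large even tori.

For $d\geq3$, the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} gives long-range order when $J>Ng_d/(2d)$, where $g_d$ is the expected number of visits of the simple random walk to its starting point. Hence
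\begin{equation}\label{twosided}
\rho^{-1}(1/\mu)\leq J_-\leq J_+\leq\frac{Ng_d}{2d}.
\end{equation}
For $d=3$ we have $\mu\leq4.7387$ \cite{PT} and $g_3<1.517$. Since $\coth0.65-1/0.65<0.2109<1/4.7387$, the Heisenberg model on $\mathbb{Z}^3$ satisfies
\[
0.65<J_-\leq J_+<0.759 .
\]

The two sides of \eqref{twosided} are very close in high dimensions. Put $\delta=1/(2d)$. Then
\[
\mu=\delta^{-1}-1-\delta+O(\delta^2),\qquad g_d=1+\delta+3\delta^2+O(\delta^3),
\]
where the first expansion is Kesten's \cite{Ke}. Also, $\rho^{-1}(x)/N=x+\frac{N}{N+2}x^3+O(x^5)$. Substituting these in \eqref{twosided}, we obtain the following statement.

\begin{cor}
For every fixed $N\geq2$, as $d\to\infty$,
\[
\delta+\delta^2+\Big(2+\frac N{N+2}\Big)\delta^3+O(\delta^4)\leq\frac{J_-}{N}\leq\frac{J_+}{N}\leq\delta+\delta^2+3\delta^3+O(\delta^4).
\]
\end{cor}

This confirms the first two terms of the $1/d$ expansion predicted by Gerber and Fisher \cite{GF}.

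\appendix

\section{Proof of Proposition~\ref{prop:cone}}\label{app:A}

Let $a=\|\varphi\|$. We may assume that $a>0$ and $J>0$. Put
\[
w(X)=\log\int e^{X\cdot\tau+\varphi(\tau)}\,d\tau,\qquad X\in\mathbb{R}^N,
\]
so that $T_J\varphi(\sigma)=w(J\sigma)$. Since $|\tau|=1$,
\begin{equation}\label{pde}
|\nabla w|\leq1,\qquad\Delta w+|\nabla w|^2=1 .
\end{equation}
For $\varphi=0$ the same formula gives $\ell(|X|)$, where $\ell(r)=\log\Phi(r^2/2)$. Note that $\ell'=\rho$, if $\rho$ is extended as an odd function. We will bound $w(X)-w(Y)$ for all pairs with $|X|\geq|Y|$, although we only need the case $|X|=|Y|$.

For $X\neq Y$, write
\[
X=(\xi+q)\nu+\zeta,\qquad Y=(\xi-q)\nu+\zeta,\qquad |\nu|=1,\quad\zeta\perp\nu,\quad q>0,
\]
and let $t=(\xi^2+q^2+|\zeta|^2)/2$. Then $|X|^2/2=t+\xi q$ and $|Y|^2/2=t-\xi q$. The condition $|X|\geq|Y|$ means that $(q,\xi,t)$ lies in
\[
\Omega=\{q\geq0,\ \xi\geq0,\ q^2+\xi^2\leq2t\}.
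\]

For a smooth function $\Psi$ of $(q,\xi,t)$,
\begin{equation}\label{grads}
\begin{aligned}
\nabla_X\Psi+\nabla_Y\Psi&=(\Psi_\xi+\xi\Psi_t)\nu+\Psi_t\,\zeta,\\
\nabla_X\Psi-\nabla_Y\Psi&=(\Psi_q+q\Psi_t)\nu+\Psi_\xi\,\zeta/q .
\end{aligned}
\end{equation}
Let $\Delta'$ be the Laplacian in the $N$ variables $(q,\zeta)$, with $\nu$ and $\xi$ held fixed. Thus $X$ and $Y$ move as mirror images of each other, and $\Delta'(w(X)-w(Y))=\Delta w(X)-\Delta w(Y)$. For $\Psi=q\psi$, a direct computation gives
\[
\Delta'\Psi=q\,\cB\psi,\qquad|\nabla_X\Psi|^2-|\nabla_Y\Psi|^2=q\,\cQ\psi,
\]
where
\begin{align*}
\cB\psi&=\psi_{qq}+\tfrac2q\psi_q+2q\psi_{qt}+(2t-\xi^2)\psi_{tt}+(N+2)\psi_t,\\
\cQ\psi&=\psi_\xi\,\cD\psi+\xi\psi_t(\psi+q\psi_q+q^2\psi_t),\\
\cD\psi&=\psi+q\psi_q+(2t-\xi^2)\psi_t .
\end{align*}
Put $\cN\psi=\cB\psi+\cQ\psi$.

Our barrier is built from the smooth function
\[
p(q,\xi,t)=\int_{-1}^1\Theta(t+\theta\xi q)\,d\theta,\qquad\text{for which}\quad q\xi p=\ell(|X|)-\ell(|Y|).
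\]
By \eqref{pde} with $\varphi=0$, we have $\cN(\xi p)=0$. On the other hand, for every constant $a$,
\[
\cN((\xi+a)p)=(\xi+a)\big[\cB p+p\,\cD p+(\xi+a)\cQ p\big].
\]
Comparing this with the case $a=0$, we get, for $q,\xi>0$,
\begin{equation}\label{resid}
\cN((\xi+a)p)=a(\xi+a)\,\cQ p .
\end{equation}

\begin{lem}\label{lem:sign}
For each $R$ there is $c_R>0$ such that $\cQ p\leq-c_R\,\xi$ at the points of $\Omega$ with $q,\xi>0$ and $t\leq R$.
\end{lem}

\begin{lem}\label{lem:comp}
Let $\psi$ be smooth on $\Omega$ and equal to $(\xi+a)p$ for large $t$. Suppose that $\cN\psi<0$ when $q,\xi>0$, and that $\cD\psi>0$ when $\xi=0$. Then $w(X)-w(Y)\leq q\psi$ whenever $|X|\geq|Y|$ and $X\neq Y$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Let $D=J^*/\rho(J^*)$. Since $\rho$ is concave on $[0,\infty)$ (Appendix~\ref{app:B}), \eqref{pde} gives
\[
\|T_J\varphi\|\leq J\leq D\rho(J).
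\]
This proves the proposition for $a\geq2D$, provided that $c\leq3/(4D^2)$. From now on $a\leq2D$.

Choose a smooth compactly supported function $g$ on $[0,\infty)$ that equals $1$ on $[0,(J^*)^2/2]$, and put $\tilde g=g+2tg'$. Below, $\rho'$ stands for $\rho'(\sqrt{2t})=\Theta+2t\Theta'$, which is positive. Choose a smooth compactly supported function $\gamma\geq0$ such that
\[
\rho'\gamma\geq|2tg''+(N+2)g'+2\Theta\tilde g| .
\]
For $\eps\in(0,1)$, set
\[
\psi=(\xi+a)p-\beta\big(ag(t)+\xi\gamma(t)\big),\qquad\beta=\eps a^2 .
\]
We take $\eps$ so small that $4D^2\eps|\tilde g|\leq\rho'$ everywhere.

By \eqref{resid},
\[
\cN\psi=a(\xi+a)\cQ p-\beta\,\cE .
\]
Here $\cE$ is smooth on $\Omega$, because the perturbation does not depend on $q$. It is a polynomial in $a$ and $\beta$, and it vanishes for $t\geq R$, where $R$ depends only on $g$ and $\gamma$. At $\xi=0$ we have $p=2\Theta$, $p_\xi=0$ and $\cD p=2\rho'$. Consequently, at $\xi=0$,
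\begin{align*}
\cD\psi&=a(2\rho'-\beta\tilde g)>0,\\
\cE&=a\big[2tg''+(N+2)g'+2\Theta\tilde g+\gamma(2\rho'-\beta\tilde g)\big]\geq0 .
\end{align*}
It follows that $\cE\geq-C\xi$ on $\Omega$, with $C$ independent of $a\leq2D$ and $\eps$.

By Lemma~\ref{lem:sign}, $\cN\psi\leq-(c_R-C\eps)a^2\xi$ for $t\leq R$. For $t>R$ we have $\cN\psi=a(\xi+a)\cQ p<0$. Fix $\eps<c_R/C$. Then Lemma~\ref{lem:comp} applies.

Take $X=J\sigma$ and $Y=J\sigma'$. Then $\xi=0$, $t=J^2/2$ and $q=J|\sigma-\sigma'|/2$, so
\[
T_J\varphi(\sigma)-T_J\varphi(\sigma')\leq\Big(a\rho(J)-\frac{\eps Ja^3}{2}\Big)|\sigma-\sigma'| .
\]
Since $J\geq2\rho(J)$, we conclude that
\[
\|T_J\varphi\|\leq\rho(J)\,a\,(1-\eps a^2)\leq\frac{\rho(J)\,a}{\sqrt{1+\eps a^2}} .
\]
The proposition follows with $c=\min(\eps,3/(4D^2))$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
Let $r_1=|X|>r_2=|Y|$ and $P=qp$. We need to bound
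\[
F=|\nabla_XP|^2-|\nabla_YP|^2=q\,\cQ p .
\]
The function $P$ is $|X-Y|$ times a smooth function of $(r_1^2,r_2^2)$. Also, $(X-Y)\cdot X$ and $(X-Y)\cdot Y$ are affine in $|X-Y|^2$ when $r_1,r_2$ are fixed. Hence $F$ is affine in $|X-Y|^2$ for fixed $r_1,r_2$. So it suffices to consider the two extreme positions, $X=r_1\be$ and $Y=-y\be$ with $y=\pm r_2$.

In these positions, both gradients are parallel to $\be$ by symmetry. Moreover, $P=2\bar\rho$, where $\bar\rho$ is the mean of $\rho$ over $[y,r_1]$. With $L=r_1-y$, we get
\begin{align*}
F=(\partial_{r_1}P)^2-(\partial_yP)^2
&=\frac4{L^2}\big(\rho(r_1)-\rho(y)\big)\big(\rho(r_1)+\rho(y)-2\bar\rho\big)\\
&=\frac4{L^3}\big(\rho(r_1)-\rho(y)\big)\int_y^{r_1}\omega(r)\rho''(r)\,dr,
\end{align*}
where $\omega(r)=(r-y)(r_1-r)$.

By Appendix~\ref{app:B}, there is $c>0$ such that $\rho'\geq c$ and $\rho''(r)+cr\leq0$ on $[0,2\sqrt R]$. The function $\rho''(r)+cr$ is odd, and $\omega(r)-\omega(-r)=2r(r_1+y)\geq0$ for $r\geq0$. Therefore, for either sign of $y$,
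\[
\int_y^{r_1}\omega\rho''\,dr\leq-c\int_y^{r_1}r\,\omega(r)\,dr=-\frac{cL^3(r_1+y)}{12}.
\]
Since $\rho(r_1)-\rho(y)\geq cL$, we obtain $F\leq-c^2(r_1^2-r_2^2)/3=-4c^2q\xi/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Let $H=w(X)-w(Y)-q\psi$ on the set $\{|X|\geq|Y|\}$. It extends continuously by zero to the diagonal.

We first show that $\limsup H\leq0$ as $r_1=|X|\to\infty$. Let $r_2=|Y|$ and $U(X)=w(X)-\ell(|X|)$. For large $r_1$,
\[
H=U(X)-U(Y)-a\,\bar\rho\,\frac{2|X-Y|}{r_1+r_2},
\]
where $\bar\rho$ is now the mean of $\rho$ over $[r_2,r_1]$. We have $1\geq\bar\rho\geq\ell(r_1)/r_1\to1$. The number $e^{U(X)}$ is the mean of $e^\varphi$ under the density proportional to $e^{X\cdot\tau}$. Hence $\min\varphi\leq U\leq\max\varphi$, and $U(X)-\varphi(X/|X|)\to0$ as $|X|\to\infty$.

Along a sequence on which $r_2$ is bounded, the last term of $H$ tends to $-2a$, while $U(X)-U(Y)\leq2a$. Along a sequence on which $r_2\to\infty$,
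\[
U(X)-U(Y)\leq a\Big|\frac X{r_1}-\frac Y{r_2}\Big|+o(1)\leq a\,\frac{2|X-Y|}{r_1+r_2}+o(1).
\]
The second inequality holds because $|X-Y|^2=(r_1-r_2)^2+r_1r_2|X/r_1-Y/r_2|^2$ and $|X/r_1-Y/r_2|\leq2$. This proves the assertion about the limit.

Suppose that $H$ is positive somewhere. By continuity, $H=H_0>0$ at a point with $\xi=\xi_0>0$. The set $\{H\geq H_0\}$ is compact and does not meet the diagonal. Choose $\xi_1\in(0,\xi_0)$ such that $\cD\psi>0$ on its intersection with $\{\xi\leq\xi_1\}$. The maximum of $H$ over $\{\xi\geq\xi_1\}$ is attained in this compact set.

At the maximum point,
\[
(\nabla w(X),-\nabla w(Y))=\nabla(q\psi-\kappa\xi)
\]
with a Lagrange multiplier $\kappa\geq0$, which vanishes unless $\xi=\xi_1$. By \eqref{grads},
\[
|\nabla w(X)|^2-|\nabla w(Y)|^2=q\,\cQ\psi-\kappa\,\cD\psi\leq q\,\cQ\psi .
\]
The variations that define $\Delta'$ do not change $\xi$, so $\Delta'H\leq0$ at this point. That is,
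\[
\Delta w(X)-\Delta w(Y)\leq q\,\cB\psi .
\]
Adding the last two inequalities and using \eqref{pde}, we get $0\leq q\,\cN\psi<0$, a contradiction.
\end{proof}

\section{Concavity of $\rho$}\label{app:B}

The concavity of $\rho$ on $[0,\infty)$ is classical and is a form of the GHS inequality; compare \cite{EMN}. We need the following quantitative version: for each $R$ there is $c>0$ such that
\[
\rho'(r)\geq c,\qquad\rho''(r)\leq-cr,\qquad0\leq r\leq R .
\]
The first bound holds because $\rho'(r)$ is the variance of $\tau\cdot\be$ under the density proportional to $e^{r\tau\cdot\be}$.

For the second, \eqref{pde} with $\varphi=0$ gives
\[
\rho'+\rho^2+(N-1)\rho/r=1 .
\]
Differentiate this equation twice. Eliminate the derivatives of $\rho/r$ by using the once differentiated equation and the identity $\rho''=r(\rho/r)''+2(\rho/r)'$. The result is
\[
\rho'''+\Big(2\rho+\frac{N+1}r\Big)\rho''=-2(\rho')^2-\frac{4\rho\rho'}r .
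\]
Therefore
\[
\rho''(r)=-r^{-N-1}e^{-2\ell(r)}\int_0^rx^{N+1}e^{2\ell(x)}\Big(2\rho'(x)^2+\frac{4\rho(x)\rho'(x)}{x}\Big)\,dx .
\]
The expression in the large parentheses is bounded below by a positive constant on $(0,R]$, and $\ell$ is bounded there. This gives the required bound.

\end{document}
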